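\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheoremstyle{my}{1.5em}{0.5em}{\em}{}{\sc}{.}{0.5em}{}
\theoremstyle{my}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\half}{{\textstyle\frac12}}

\numberwithin{equation}{section}
\renewcommand{\subsection}{\par\medskip\noindent\refstepcounter{subsection}{\bf
(\arabic{section}\alph{subsection}) }}

\begin{document}
\title{Floer homology and the monodromy \\ of the Enriques threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
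\section{Introduction}

Write $Aut(M)$ for the group of symplectic automorphisms of a closed symplectic manifold $M$. Suppose that $M$ is a fibre in a family of K\"ahler manifolds with locally constant K\"ahler class. The base $\BB$ of the family then maps to $BAut(M)$, and there is a monodromy homomorphism
\begin{equation} \label{eq:mon}
\pi_1(\BB) \longrightarrow \pi_0(Aut(M)).
\end{equation}
Seidel's lectures \cite{lectures} raise the question of how much of the topology of a moduli space survives under this map. They show that one kind of loop, whose monodromy is a squared Dehn twist, usually does. One would like to know when all loops do.

Injectivity of \eqref{eq:mon} is known for the Milnor fibres of type $A$ \cite{ks} and for the del Pezzo surface of degree four \cite{lectures,evans}; see \cite{llw} for further rational surfaces. Sheridan and Smith \cite{ss} proved it for certain $K3$ surfaces whose relevant moduli space is a curve, by combining mirror symmetry with \cite{bb}. For other $K3$ surfaces, gauge theory detects squared Dehn twists after abelianization \cite{smirnov,me}. Here we treat a Calabi-Yau threefold with eleven moduli.

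Let $X$ be a $K3$ surface with a free holomorphic involution $\iota$, and $C$ an elliptic curve. The {\em Enriques threefold} \cite{fhsv} is
\[
W = (X \times C)/(\iota,-1).
\]
It has trivial canonical bundle, $b_1 = 0$, $h^{1,1} = h^{2,1} = 11$, and fundamental group $\Z^2 \rtimes \Z/2$. A K\"ahler class on $W$ consists of a K\"ahler class $\kappa$ on $X/\iota$ and one on $C$. Let $\BB$ be the moduli stack of Enriques threefolds carrying that class, described explicitly in (4c).

\begin{theorem} \label{th:main}
(1) Suppose that $\kappa$ is not orthogonal to any class of square $-2$ in $H^2(X/\iota;\Z)$. Then $\pi_1(\BB) \rightarrow \pi_0(Aut(W))$ is injective, and $\BB \rightarrow BAut(W)$ is injective on all homotopy groups.

(2) For arbitrary $\kappa$, any element of the kernel is represented by a loop of marked threefolds which becomes contractible when the K\"ahler class is forgotten.
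\end{theorem}

The condition in (1) excludes only a locally finite union of hyperplanes, so it allows integral classes. The group $\pi_1(\BB)$ is an extension of an arithmetic group by a group whose abelianization has infinite rank, and the latter acts trivially on cohomology.

Knowing that an automorphism of $X$ is nontrivial is not enough for this, since one gains room for isotopies on passing to $X \times C$. What we need is an estimate on the size of Floer homology. Let $X$ be any $K3$ surface with K\"ahler class $\kappa$, and assume that
\[
N = H^2(X;\Z) \cap \kappa^\perp
\]
has signature $(2,n)$, $n \geq 1$. A {\em root} is an element of $N$ of square $-2$. Let $D$ be the symmetric space of positive two-planes in $N_\R$, and $D^\circ$ the complement of the {\em mirrors} $\delta^\perp$ of all roots $\delta$. This carries a family of $K3$ surfaces with K\"ahler class $\kappa$, so every $\gamma \in \pi_1(D^\circ)$ has a monodromy map $\phi_\gamma \in Aut(X)$. Fix a generic base point, and let $|\gamma|$ be the infimum of the lengths of based loops representing $\gamma$.

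\begin{theorem} \label{th:rank}
Suppose that no two roots have intersection number $\pm 1$. Then there are Lagrangian spheres $G_1,\dots,G_r \subset X$ and a constant $c>0$ such that
\[
\sum_{i,j} \dim HF^*(G_i,\phi_\gamma(G_j)) \;\geq\; c\,|\gamma|
\qquad \text{for all $\gamma \in \pi_1(D^\circ)$.}
\]
\end{theorem}

\begin{cor} \label{th:stable}
Under the same assumption, if $\phi_\gamma \times id$ is a Hamiltonian automorphism of $X \times T^2$, then $\gamma = 1$.
\end{cor}

The proof decomposes a vanishing cycle, in the Fukaya category, into special Lagrangian spheres. The total area of the pieces, called the mass, is a function on the universal cover of $D^\circ$. A single inequality, Lemma \ref{th:cos}, is then used twice. It bounds the mass by ranks of Floer groups, and it shows that the mass is convex along shortest paths, even where these bend around a mirror. Mirror symmetry is not used.

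Several of the ideas have earlier sources. Decompositions into special Lagrangians were predicted by Thomas-Yau \cite{ty} and Joyce \cite{joyce}. The formalism is that of Bridgeland \cite{bridgeland}, restricted to rigid objects in the spirit of \cite{huybrechts,hms}. Geodesic convexity of masses appears in \cite{criterion} as a criterion for contractibility of spaces of stability conditions, and according to \cite{components} a proof of convexity for derived categories has been announced; we use neither. The role of cosines and of convexity is modelled on length functions in Teichm\"uller theory \cite{kerckhoff}.

Two limitations should be stated. We prove nothing about surjectivity of \eqref{eq:mon}. Also, the assumption in Theorem \ref{th:rank} fails when $\kappa$ is a rational class on a $K3$ surface, so the question of injectivity for polarized $K3$ surfaces is not settled here (see Remark \ref{th:ade}).

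\section{Special Lagrangian spheres}

\subsection
In this section and the next, no assumption is made on the intersection numbers of roots. We regard $Z = x+iy \in N_\C$ as the linear function $Z(a) = Z \cdot a$ on $N$. Let $P$ be one component of the set of those $Z$ for which $x,y$ span a positive plane, and $Q \subset P$ the subset where $x,y$ are orthonormal, so that $D = Q/S^1$. Let $P^\circ$ and $Q^\circ$ be the subsets where $Z(\delta) \neq 0$ for all roots. For $Z \in Q$, the component of a root $\delta$ orthogonal to $x,y$ has square $-2-|Z(\delta)|^2$. Hence, locally uniformly on $P$,
\begin{equation} \label{eq:support}
\|\delta\| \leq \mathit{const}\,(1+|Z(\delta)|) \quad \text{for all roots $\delta$,}
\end{equation}
where $\|\cdot\|$ is any norm. In particular, only finitely many roots have $|Z(\delta)|$ below a given bound. We call $Z$ {\em generic} if it takes linearly independent pairs in $N$ to $\R$-linearly independent pairs in $\C$. Generic points are dense.

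By the Torelli theorem, surjectivity of the period map \cite[Chapter VIII]{bhpv} and Yau's theorem, $Q^\circ$ parametrizes a smooth family of marked $K3$ surfaces. Each has a Ricci-flat K\"ahler form $\omega$ of class $\kappa$, and a holomorphic two-form $\Omega$ whose class is a positive multiple of $Z$. Moser's argument identifies the fibres along any path. A point $\sigma$ of the universal cover $\tilde{Q}^\circ$ therefore gives a Calabi-Yau structure on the fixed symplectic manifold $X$, up to graded Hamiltonian isotopy. We write $Z,Z'$ for the images of $\sigma,\sigma'$.

\subsection
We use the triangulated envelope of the $\Z$-graded Fukaya category of $X$, over the Novikov field with complex coefficients, which is algebraically closed. The following facts are standard, see \cite[Sections 8 and 9]{quartic}, \cite[Section 5]{ss} and \cite{oh}.
\begin{itemize}
\item $\Hom^*(A,B)$ is finite-dimensional, its Euler characteristic is $\chi(A,B) = -[A]\cdot[B]$, and $\Hom(A,B)$ is dual to $\Hom(B,A[2])$.
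\item A graded Lagrangian sphere $S$ gives an object with $\Hom^*(S,S) \cong H^*(S^2)$. Its isomorphism class depends only on the graded Hamiltonian isotopy class of $S$. Graded symplectic automorphisms act by exact equivalences.
\item The Dehn twist along $S$ acts on objects as the algebraic twist $T_S(E) = \mathit{Cone}(\Hom^*(S,E) \otimes S \rightarrow E)$.
\end{itemize}
An object $E$ is {\em rigid} if $\Hom(E,E[1]) = 0$. Mukai's lemma \cite[Lemma 2.7]{hms} says that if $A \rightarrow E \rightarrow B$ is an exact triangle with $\Hom^{\leq 0}(A,B) = 0$ and $E$ rigid, then $A$ and $B$ are rigid.

A {\em $\sigma$-stable sphere of phase $\varphi \in \R$} is an embedded graded Lagrangian sphere whose grading, the chosen lift of $\pi^{-1}\arg(\Omega|S)$, is the constant $\varphi$. The shift $[1]$ adds one to the phase. We extend this notion to $\sigma \in \tilde{P}^\circ$ using the action of the universal cover of $GL_2^+(\R)$, which keeps the spheres and reparametrizes the phases so that $Z(S) \in \R_{>0}\,e^{i\pi\varphi}$ continues to hold.

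\begin{lemma} \label{th:basic}
(1) The stable spheres of phase $\varphi$ correspond bijectively to the simple roots in the positive system $\{\delta : Z(\delta) \in \R_{>0}\,e^{i\pi\varphi}\}$.

(2) A $\sigma$-stable sphere remains stable for all $\sigma'$ near $\sigma$, with continuously varying phase.

(3) The stable spheres of phase $0$ do not change along a path in $\tilde{P}^\circ$ on which $y$ is constant.

(4) If $S \not\cong S'$ are stable of phases $\varphi \geq \varphi'$, then $\Hom(S,S') = 0$.
\end{lemma}

\proof (1) Take $\varphi = 0$ and $Z \in Q^\circ$. Hyperk\"ahler rotation gives a complex structure with Picard lattice $N \cap y^\perp$ and K\"ahler class proportional to $x$. Its smooth rational curves are exactly the special Lagrangian spheres of phase $0$, and their classes are the simple roots.

(2) If one adjusts the angle of rotation, the class of the curve stays of type $(1,1)$. The curve then deforms, giving a Lagrangian isotopy of spheres, which is Hamiltonian. Statement (3) follows from (1) and (2).

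(4) If $\varphi > \varphi'$, make the spheres transverse by a small perturbation. The degree of an intersection point is then arbitrarily close to $\varphi - \varphi' + (\alpha_1+\alpha_2)/\pi$, where $\alpha_k \in (0;\pi)$ are the angles between the tangent planes \cite{ty,joyce}. It is therefore positive. If $\varphi = \varphi'$, the two classes are linearly independent, and by (2) we can perturb $\sigma$ to reach the previous case. \qed

\subsection
Let $\delta$ be a root and $s_\delta(a) = a + (a \cdot \delta)\delta$ its reflection. Take a small $s_\delta$-invariant ball $B \subset P$ around a point which lies on $\delta^\perp$ and on no other mirror. Let $\tilde{B} \subset \tilde{P}^\circ$ be a component of the preimage of $B \setminus \delta^\perp$. On $B$, the number $|Z(\delta)|$ is smaller than $|Z(a)|$ for any root $a \neq \pm\delta$, so $\delta$ is always simple. Hence there is a sphere $S$ of class $\delta$ which is stable throughout $\tilde{B}$. Let $g: \tilde{B} \rightarrow \tilde{B}$ be the lift of $s_\delta$ which increases the phase of $S$ by one.

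\begin{lemma} \label{th:twist}
The $g\sigma$-stable spheres are obtained from the $\sigma$-stable ones by applying $T_S^{\pm 1}$, without change of phase.
\end{lemma}

\proof By the Torelli theorem, the Calabi-Yau surfaces at $Z$ and $s_\delta Z$ are isomorphic. With this identification, a path from $\sigma$ to $g\sigma$ becomes a meridian around a nodal degeneration. On that degeneration, $\kappa$ is a positive combination of ample classes, namely nearby rational classes in $N^\perp$. The Picard-Lefschetz theorem \cite[(1c)]{lectures} therefore applies, and the monodromy is the Dehn twist along a vanishing cycle $V$. It carries the standard grading, because $\Omega$ extends over the smooth part of the nodal fibre. This proves the statement with $T_V^{\pm 1}$ in place of $T_S^{\pm 1}$.

Applying this to $S$ gives $T_V(S) \cong S[\mp 1]$. The map $S \rightarrow T_V(S)$ then vanishes, so $S$ is a direct summand of $\Hom^*(V,S) \otimes V$. Hence $S$ is isomorphic to a shift of $V$. \qed

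\section{Filtrations and mass}

\subsection
Let $\PP_\sigma(\varphi)$ be the category of iterated extensions of $\sigma$-stable spheres of phase $\varphi$. By Lemma \ref{th:basic}(4), it is the heart of a bounded $t$-structure on the triangulated subcategory generated by these spheres. It has finite length, and the spheres are its simple objects.

We say that $E$ is {\em $\sigma$-filtered} if it has a finite filtration by objects $E_{\geq \varphi}$, whose successive cones $E_\varphi$ lie in $\PP_\sigma(\varphi)$, with the largest phase at the bottom. Such a filtration is unique, again by Lemma \ref{th:basic}(4). If $E$ is rigid, so are its {\em factors} $E_\varphi$. The Jordan-H\"older factors $A$ of all the $E_\varphi$, counted with multiplicity, are the {\em constituents} of $E$. Their phases are denoted by $\varphi_A$, and the {\em mass} is
\[
m_E(\sigma) = \sum_A |Z(A)| = \sum_\varphi |Z(E_\varphi)|.
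\]
The next two lemmas compare these notions at nearby points.

\begin{lemma} \label{th:break}
Let $\delta$ be a root with $Z(\delta) \in \R_{>0}\,e^{i\pi\varphi}$. Then $\sigma$ has a neighbourhood with the following property. If $\sigma'$ lies in it, and $\pm\delta$ are the only roots $a$ with $Z'(a) \in \R Z'(\delta)$, then the $\sigma'$-stable sphere $L$ of class $\delta$ and phase close to $\varphi$ belongs to $\PP_\sigma(\varphi)$.
\end{lemma}

\proof After rotating $Z$ and $Z'$, we may assume that $\varphi$ and the phase of $L$ are both $0$. The root $\delta$ can be taken to a simple root by simple reflections, passing only through positive roots. We use induction on the least number of reflections needed, for all $\sigma$ at once. If $\delta$ is simple, apply Lemma \ref{th:basic}(2). Otherwise, choose a simple root $\alpha$ such that $s_\alpha\delta$ is positive and needs fewer reflections. Let $S \in \PP_\sigma(0)$ be the stable sphere of class $\alpha$.

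The projection $x_* = x + \half(x \cdot \alpha)\alpha$ pairs positively with all simple roots other than $\alpha$. Thus $x_*+iy$ lies on exactly one mirror, and we take a ball $B$ around it as in (1c). Keeping $y$ fixed, move $x$ in a straight line towards $x_*$, stopping at some $x_1 \neq x_*$ with $x_1+iy \in B$. This takes $\sigma$ to a point $\sigma_1$ with $\PP_{\sigma_1}(0) = \PP_\sigma(0)$.

If $\sigma'$ is close to $\sigma$, the parallel path takes it to a point close to $\sigma_1$, lying over some $x_1'+iy'$. Since $y' \cdot \alpha \neq 0$, we can continue in a straight line inside $B \setminus \alpha^\perp$ to $s_\alpha x_1' + iy'$. The imaginary part has remained constant, so $L$ is still stable of phase $0$. The endpoint is $g^{\pm 1}\sigma_2$, where $\sigma_2$ is close to $\sigma_1$ and lies over $x_1' + i s_\alpha y'$. By Lemma \ref{th:twist}, $L \cong T_S^{\pm 1}(L_2)$ for a $\sigma_2$-stable sphere $L_2$ of phase $0$ and class $s_\alpha\delta$. By induction, $L_2 \in \PP_{\sigma_1}(0)$.

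It follows that $L$ lies in the triangulated category generated by $S$ and the simple objects of $\PP_\sigma(0)$ with $|Z| \leq |Z(s_\alpha\delta)|$. These form a finite set $\{S_j\}$, independent of $\sigma'$. We may assume that all $S_j$ are $\sigma'$-stable with phases in $(-1;1)$. Then $\Hom^{<0}(S_j,L) = \Hom^{<0}(L,S_j) = 0$ for all $j$, which forces $L$ to lie in the heart. \qed

\begin{lemma} \label{th:refine}
Given $\sigma$ and $R,\epsilon>0$, the following holds for all generic $\sigma'$ sufficiently close to $\sigma$. Every rigid $E \in \PP_\sigma(\varphi)$ with $|Z(E)| \leq R$ is $\sigma'$-filtered. Its $\sigma'$-constituents are the successive quotients of a filtration of $E$ in $\PP_\sigma(\varphi)$, and their phases are within $\epsilon$ of $\varphi$.
\end{lemma}

\proof Up to shift, only finitely many simple objects are involved. On the category which they generate, the phase of $Z'$ is a slope function with values close to $\varphi$. We use the words slope-stable and slope-semistable with respect to it. The possible values of $|Z(E)|$ form a finite set, and we argue by induction on them. If $E$ is not slope-semistable, its Harder-Narasimhan factors are rigid, and the induction hypothesis applies to them.

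Suppose that $E$ is slope-semistable. Rigidity gives $\chi(E,E)>0$. By genericity, each slope-stable factor $F$ has class a positive multiple of $[E]$, so $0 < \chi(F,F) = 2 - \dim\Hom(F,F[1])$. Since $N$ is even, $F$ is rigid and its class is a root $\delta$, the same for all factors. Two slope-stable objects of class $\delta$ have $\chi = 2$, so there is a nonzero map in one direction, and they are isomorphic. Hence $E$ is a direct sum of copies of $F$.

By Lemma \ref{th:break}, the $\sigma'$-stable sphere $L$ of class $\delta$ lies in $\PP_\sigma(\varphi)$. If it were not slope-semistable, the first case would give it a $\sigma'$-filtration with several phases, contradicting uniqueness. Since $\delta$ is primitive, $L$ is slope-stable, and so $F \cong L$. \qed

\begin{prop} \label{th:filtered}
A rigid object $E$ which is filtered at one point of $\tilde{P}^\circ$ is filtered at every point. For $\sigma'$ close to $\sigma$, the $\sigma'$-filtration refines the $\sigma$-filtration, with each $E_\varphi$ breaking into factors of phase close to $\varphi$. Moreover,
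\begin{equation} \label{eq:squeeze}
\sum_\varphi |Z'(E_\varphi)| \;\leq\; m_E(\sigma') \;\leq\; \sum_A |Z'(A)|,
\end{equation}
where the sums are over the factors and constituents at $\sigma$.
\end{prop}

\proof First suppose that $E$ is filtered, with bounded mass, at a sequence of generic points $\sigma_k \rightarrow \sigma$. By \eqref{eq:support}, the classes of the constituents lie in a finite set. For large $k$, Lemma \ref{th:break} puts each constituent in some $\PP_\sigma(\varphi)$, where $\varphi$ is close to its phase and belongs to a fixed discrete set. The order of the phases is therefore weakly preserved. So $E$ is $\sigma$-filtered, and $m_E(\sigma_k) \rightarrow m_E(\sigma)$.

Now suppose that $E$ is $\sigma$-filtered. Lemma \ref{th:refine} and the triangle inequality give the local statements for generic $\sigma'$, and the previous paragraph extends them to all nearby $\sigma'$. Thus $E$ is filtered on an open set. The two bounds in \eqref{eq:squeeze} agree to first order at $\sigma$, so $m_E$ is differentiable on that set, with
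\begin{equation} \label{eq:dm}
dm_E = \sum_A \re\big(e^{-i\pi\varphi_A}\, dZ(A)\big).
\end{equation}
By \eqref{eq:support}, $d\log m_E$ is bounded locally uniformly on $\tilde{P}^\circ$. Hence the mass stays bounded along any compact path, up to the first point where the path might leave the open set. The first paragraph shows that $E$ is filtered at that point as well. \qed

\medskip
From now on, $E$ denotes an object as in this Proposition, for instance any sphere which is stable somewhere. The restriction of $m_E$ to $\tilde{Q}^\circ$ is invariant under rotation, so it defines a function on the universal cover $\tilde{D}^\circ$.

\begin{cor} \label{th:interior}
$m_E$ is convex along geodesics in $\tilde{D}^\circ$.
\end{cor}

\proof After a rotation, the horizontal lift to $Q$ of a geodesic has the form $x_t = \cosh(\lambda_1 t)x + \sinh(\lambda_1 t)\nu_1$, $y_t = \cosh(\lambda_2 t)y + \sinh(\lambda_2 t)\nu_2$. For any $a \in N$, the functions $|x_t \cdot a|$ and $|y_t \cdot a|$ are convex, and hence so is $|Z_t(a)|$. By \eqref{eq:squeeze}, the continuous function $m_E$ is touched from below by a convex function near each point. \qed

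\subsection
Let $S$ be $\sigma$-stable of phase $\theta$. For a nonzero map $f: S \rightarrow E[k]$, define its {\em angle} $\mu(f)$ to be the largest $\mu$ such that $f$ factors through $(E[k])_{\geq \theta+\mu}$. There is then a nonzero map from $S$ to some constituent of $E[k]$ of phase $\theta+\mu(f)$. Lemma \ref{th:basic}(4) and duality imply that $0 \leq \mu(f) \leq 2$. By Proposition \ref{th:filtered}, $\mu(f)$ depends continuously on $\sigma$ as long as $S$ remains stable. The angle defines a filtration of $\Hom^*(S,E)$.

\begin{lemma} \label{th:cos}
If $f$ runs through a homogeneous basis of $\Hom^*(S,E)$ adapted to this filtration, then
\[
\sum_A \chi(S,A)\cos\pi(\varphi_A-\theta) \;\geq\; \sum_f \cos\pi\mu(f) \;\geq\; -\dim\Hom^*(S,E).
\]
\end{lemma}

\proof Consider the spectral sequence which starts with $\bigoplus_{\varphi,k} \Hom(S,E_\varphi[k])$ and converges to $\Hom^*(S,E)$. Give a generator of $\Hom(S,E_\varphi[k])$ the weight $\cos\pi\mu$, where $\mu = \varphi+k-\theta \in [0;2]$. The first sum in the statement is the total weight of the first page, and the second sum is that of the last page.

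A differential raises $k$ by one and increases $\varphi$. It therefore cancels generators in pairs with $0 \leq \mu$ and $\mu+1 \leq \mu' \leq 2$. Since $\cos\pi t$ is increasing on $[1;2]$, such a pair has weight $\cos\pi\mu + \cos\pi\mu' \geq 0$. So the total weight cannot increase from one page to the next. \qed

\section{Shortest paths and mirrors}

\subsection
Assume from now on that no two roots have intersection number $\pm 1$. The roots whose mirrors pass through a given point span a negative definite lattice. They are therefore $\pm\delta_1,\dots,\pm\delta_k$, with the $\delta_i$ pairwise orthogonal.

We use the following theorem of Allcock \cite{allcock}. In a complete simply connected manifold of nonpositive curvature, take a locally finite collection of complete totally geodesic submanifolds of codimension two, which are orthogonal wherever they meet. Then their complement is aspherical, and the metric completion of its universal cover is a $CAT(0)$ space. Denote this completion, in our case, by $\hat{D} \supset \tilde{D}^\circ$.

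Let $p \in \hat{D}$ lie over a point whose mirrors are $\delta_1^\perp,\dots,\delta_k^\perp$. Linking numbers show that the $k$ meridians generate a subgroup $\Z^k \subset \pi_1(D^\circ)$, and this is the stabilizer of $p$. The tangent cone at $p$ is the product of a Euclidean space and $k$ flat two-dimensional cones of infinite angle. Near $p$, the preimage of $\delta_i^\perp$ is the fixed point set of a meridian, hence convex. It follows that any geodesic segment in $\hat{D}$ consists of finitely many pieces, each of which lies in one stratum and projects to a geodesic in $D$.

Suppose that such a geodesic has a corner at $p$. Choose $Z_p \in Q$ over $p$, and let $Z^\pm(s)$, $s \geq 0$, be the horizontal lifts of the two pieces leaving $p$. Write $v^\pm \in N_\C$ for their initial velocities, and $v_0^\pm$ for the components of these orthogonal to all $\delta_i$. The two tangent rays form a geodesic in the tangent cone, hence a geodesic of constant speed in each factor. This means that
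\begin{equation} \label{eq:corner}
v_0^+ = -v_0^-, \qquad v^\pm(\delta_i) = r_i e^{i\pi\theta_i^\pm}, \qquad |\theta_i^+-\theta_i^-| \geq 1 \;\text{ if $r_i>0$},
\end{equation}
where $\pi\theta_i$ is the real-valued angular coordinate on the $i$-th cone. If one of the two pieces lies in $\tilde{D}^\circ$, then all $r_i$ are positive, and so the other piece lies in $\tilde{D}^\circ$ too. Consequently, a geodesic which starts in $\tilde{D}^\circ$ leaves it only at isolated corners.

\subsection
Across these corners, convexity is no longer a formal matter.

\begin{prop} \label{th:convex}
Along any geodesic in $\hat{D}$ with endpoints in $\tilde{D}^\circ$, the function $m_E$ extends continuously over the corners and is convex.
\end{prop}

\proof Consider a corner $p$, and write $m^\pm(s)$ for the mass on the two pieces. These functions are convex for $s>0$. We have to show that they have the same limit at $s = 0$, and that the sum of their derivatives has a nonnegative limit.

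Call the roots $\pm\delta_i$ {\em light} and all others {\em heavy}. Given $\epsilon>0$, by \eqref{eq:support} there is a neighbourhood $U$ of $p$, with $U^\circ = U \cap \tilde{D}^\circ$ a product in polar coordinates, on which
\begin{equation} \label{eq:heavy}
|Z(a)-Z_p(a)| \leq \epsilon\, |Z_p(a)| \quad \text{for all heavy $a$.}
\end{equation}
Here points are lifted to $Q$ horizontally along the rays from $p$. If $U$ is small, each $\delta_i$ is always simple, since it is not a combination of the other light roots. It is therefore represented by a sphere $S_i$ which is stable throughout $U^\circ$, and we may take its phase to be the coordinate $\theta_i$. At a point where $\theta_i = \theta_j$, $i \neq j$, the spheres $S_i$ and $S_j$ are holomorphic curves for the same complex structure, with intersection number zero. They are disjoint, so $\Hom^*(S_i,S_j) = 0$.

\medskip
{\em Step 1: the heavy constituents.} For small $s$, light constituents contribute positively to $dm^\pm/ds$ in \eqref{eq:dm}, and heavy ones contribute at least $-\mathit{const}\cdot m^\pm$. Hence $m^\pm$ is bounded as $s \rightarrow 0$. Set
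\[
M(\sigma) = \sum_{A \text{ heavy}} |Z_p(A)|,
\]
and choose $R$ such that $M \leq R$ on both pieces near $p$. Let $\Phi \subset \R$ be the set of those $\varphi$ for which some root $a$ satisfies $Z_p(a) \in (0;2R]\,e^{i\pi\varphi}$. It is discrete and invariant under integer translations. We take $\epsilon$ much smaller than its gaps.

At a point of $U^\circ$ where $M \leq 2R$, every heavy constituent has phase within $\epsilon$ of a unique $\varphi \in \Phi$. Let $e_\varphi$ be the sum of the classes of the heavy constituents belonging to $\varphi$, taken modulo the $\delta_i$. Then $M = \sum_\varphi |Z_p(e_\varphi)|$.

We claim that $M \leq R$ on all of $U^\circ$, and that the $e_\varphi$ are constant. Compare a point $\sigma \in U^\circ$ with a sufficiently close $\sigma'$. For each factor $F$ of $E$ at $\sigma$, the heavy constituents of $F$ at either point have nearly the same $Z_p$-phase, by \eqref{eq:heavy}, and their $Z_p$-values add up to $Z_p(F)$. So $M(\sigma)$ and $M(\sigma')$ differ by a factor of at most two. If one of them is at most $R$, the $e_\varphi$ are defined at both points. They agree there, because one filtration refines the other. Since $U^\circ$ is connected, the claim follows.

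\medskip
{\em Step 2: the derivative.} On $U^\circ$, put
\[
h_i = \half\sum_A \chi(S_i,A)\cos\pi(\varphi_A-\theta_i).
\]
By Step 1, the heavy constituents are bounded in number, and their classes lie in a finite set. Hence $h_i = n_i + O(1)$, where $n_i$ is the number of constituents which are shifts of $S_i$. We have $v^\pm(A) = v_0^\pm(A) + \half\sum_i \chi(S_i,A)\,v^\pm(\delta_i)$, so \eqref{eq:dm} gives
\begin{equation} \label{eq:slopes}
\frac{dm^\pm}{ds} = \sum_{\varphi \in \Phi} \re\big(e^{-i\pi\varphi} v_0^\pm(e_\varphi)\big) + \sum_i (r_i+o(1))\,h_i^\pm(s) + o(1)
\end{equation}
as $s \rightarrow 0$. A bounded convex function satisfies $s\,dm^\pm/ds \rightarrow 0$. Therefore $s\,n_i \rightarrow 0$, the total mass of the light constituents tends to zero, and both $m^\pm$ converge to $M$. This proves continuity.

By \eqref{eq:corner}, the first terms in \eqref{eq:slopes} for the two signs cancel. The $h_i$ are bounded below, and $\epsilon$ can be made arbitrarily small by shrinking $U$. So it remains to show that, for small $s$,
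\begin{equation} \label{eq:goal}
h_i^+(s) + h_i^-(s) \geq -\mathit{const}\cdot\epsilon.
\end{equation}

\medskip
{\em Step 3: following the angles.} Fix $i$. After exchanging the two pieces if necessary, $\theta_i^+(s) - \theta_i^-(s) \geq 1-\epsilon$. Join the two points by a path in $U^\circ$ along which $\theta_i$ increases. For a nonzero homogeneous $f \in \Hom^*(S_i,E)$, let $\mu^-$ and $\mu^+$ be the values of $\mu(f)$ at the beginning and end of the path.

Whenever $0<\mu(f)<2$, the constituent of phase $\theta_i+\mu(f)$ which receives a map from $S_i$ cannot be a shift of $S_i$ or of another $S_j$. It is heavy, so $\theta_i+\mu(f)$ is within $\epsilon$ of $\Phi$. By continuity, $\theta_i+\mu(f)$ varies by at most $2\epsilon$ on any interval of time during which $0<\mu(f)<2$.

Suppose that $\mu^- < 2-2\epsilon$. Since $\theta_i$ increases, $\mu(f)$ then never reaches $2$. If it is $0$ at some time, then $\mu^+ \leq 2\epsilon$. If not, then $\mu^+ \leq \mu^- - 1 + 3\epsilon$. Thus one of
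\[
\mu^- \geq 2-2\epsilon, \qquad \mu^+ \leq 2\epsilon, \qquad \mu^- \geq \mu^+ + 1 - 3\epsilon
\]
always holds, and each of them implies that $\cos\pi\mu^- + \cos\pi\mu^+ \geq -3\pi\epsilon$. Any two filtrations of a vector space admit a common adapted basis. Choose one for the two filtrations of $\Hom^*(S_i,E)$, and apply Lemma \ref{th:cos} at both ends of the path. This gives \eqref{eq:goal}, with a constant depending only on $\dim\Hom^*(S_i,E)$. \qed

\begin{remark} \label{th:ade}
Without the assumption on roots, the light roots at $p$ can form any system of type $ADE$. Allcock's theorem then no longer applies as stated. In addition, Step 3 fails, because $S_i$ can map to other light constituents whose phases move along the path. These are the only places where orthogonality of mirrors is essential for Theorem \ref{th:rank}.
\end{remark}

\section{Monodromy}

\subsection
We now prove Theorem \ref{th:rank}. If there are no roots, $D^\circ = D$ is contractible, so we assume that there are some. The isometries of $H^2(X;\Z)$ which fix $\kappa$ and preserve $P$ act on $N$ as an arithmetic lattice $\Gamma \subset O(2,n)$. Every root has infinite $\Gamma$-orbit. The lines spanned by roots therefore accumulate on a nonempty closed $\Gamma$-invariant set of isotropic lines. A lattice acts minimally on a flag manifold \cite[Lemma 8.5]{mostow}, so they accumulate at every isotropic line.

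Let $\sigma_0 \in \tilde{Q}^\circ$ lie over the generic base point, with $Z_0 = x+iy$. Every root $\delta$ is represented by a $\sigma_0$-stable sphere, of some phase $\varphi$. Put
\[
u(\delta) = \frac{e^{i\pi\varphi}\,\delta}{|Z_0(\delta)|} = \half Z_0 + u'(\delta), \qquad
u'(\delta) \in \C\bar{Z}_0 \oplus \langle x,y\rangle^\perp_\C.
\]
Isotropic rays are spanned by the vectors $\cos(\pi\varphi)x + \sin(\pi\varphi)y + \nu$, where $\nu \in \langle x,y\rangle^\perp$ has square $-1$. As $\delta$ approaches such a ray, $u'(\delta)$ tends to $\half e^{2\pi i\varphi}\bar{Z}_0 + e^{i\pi\varphi}\nu$. These limits have average zero, and they span $\C\bar{Z}_0 \oplus \langle x,y\rangle^\perp_\C$ over $\R$. So we can find finitely many $\sigma_0$-stable spheres $G_j$, of classes $\delta_j$ and phases $\varphi_j$, such that $0$ is an interior point of the convex hull of the $u'(\delta_j)$. This has two consequences.

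First, there are $t_j>0$ with $\sum_j t_j e^{i\pi\varphi_j}\delta_j = Z_0$. Pair this equation with $\sum_A e^{-i\pi\varphi_A}[A]$, where $A$ runs through the constituents of $E$ at $\sigma_0$, and take real parts. By Lemma \ref{th:cos},
\begin{equation} \label{eq:upper}
m_E(\sigma_0) = -\sum_{j,A} t_j\,\chi(G_j,A)\cos\pi(\varphi_A-\varphi_j) \leq \sum_j t_j \dim\Hom^*(G_j,E).
\end{equation}

Secondly, the derivative of $\log m_{G_j}$ at $\sigma_0$ in a direction $v \in \langle x,y\rangle^\perp_\C$ is $\re(v \cdot \overline{u'(\delta_j)})$. Hence there is a $c_0>0$ such that, in every unit direction, some $m_{G_j}$ has derivative at least $c_0$. Apply this to the geodesic in $\hat{D}$ from $\sigma_0$ to $\gamma\sigma_0$, whose length is $|\gamma|$. By Proposition \ref{th:convex}, for some $j$ we have
\begin{equation} \label{eq:lower}
m_{G_j}(\gamma\sigma_0) \geq m_{G_j}(\sigma_0) + c_0|\gamma|.
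\end{equation}

The Calabi-Yau structure at $\gamma\sigma_0$ is the pullback by $\phi_\gamma$ of that at $\sigma_0$. So the left hand side of \eqref{eq:lower} equals $m_E(\sigma_0)$ for $E = \phi_\gamma(G_j)$, with any choice of grading. Together, \eqref{eq:upper} and \eqref{eq:lower} prove Theorem \ref{th:rank}.

\subsection
Next, Corollary \ref{th:stable}. Let $K \subset \pi_1(D^\circ)$ be the subgroup of those $\gamma$ for which $\phi_\gamma \times id$ is Hamiltonian. Take circles $l,l' \subset T^2$ which meet transversally in one point, and consider the spin Lagrangian submanifolds
\[
G_i \times l, \quad \phi_\gamma(G_j) \times l' \;\subset\; X \times T^2.
\]
On $X$, use the generic almost complex structures which define $HF^*(G_i,\phi_\gamma(G_j))$. They admit no nonconstant holomorphic spheres or discs. Multiply them with a constant complex structure on $T^2$. All holomorphic spheres, discs and Floer strips in the product then project to constants in $T^2$, since the projections have zero area. The two products are therefore unobstructed, with zero bounding cochains. Their Floer strips are those in $X$, and are regular, so their Floer homology is $HF^*(G_i,\phi_\gamma(G_j))$.

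By Hamiltonian invariance \cite{fooo}, the dimension of this group is a lower bound for the number of transverse intersection points after any Hamiltonian isotopy. For $\gamma \in K$, we can move $\phi_\gamma(G_j) \times l'$ to a fixed perturbation of $G_j \times l'$. So the dimensions are bounded independently of $\gamma \in K$. By Theorem \ref{th:rank}, $K$ has a bounded orbit in $\hat{D}$.

A group with a bounded orbit in a complete $CAT(0)$ space has a fixed point \cite[Corollary II.2.8]{bh}. Hence $K$ lies in one of the stabilizers $\Z^k$ from (3a). In particular, only finitely many mirrors have nonzero linking number with some element of $K$. On the other hand, monodromy extends to the orbifold fundamental group of $D^\circ/\Gamma$, and $K$ is normal in that group. This finite set of mirrors is therefore $\Gamma$-invariant, hence empty. Linking numbers detect all elements of $\Z^k$, so $K$ is trivial.

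\subsection
Finally, we return to $W$. We regard $\kappa$ as a class on $X$. Write $\Lambda = H^2(X;\Z)$, and let $\Lambda^\pm$ be the eigenlattices of $\iota^*$. We recall from \cite[Chapter VIII]{bhpv} that $\Lambda^+$ is the pullback of $H^2(X/\iota;\Z)$, so all its squares are divisible by four, and that
\[
\Lambda^- \cong U \oplus U(2) \oplus E_8(-2),
\]
where $U$ is the hyperbolic plane. Both $U$-coordinates of a class of square $-2$ in $\Lambda^-$ are odd. Any two such classes therefore have even intersection number. Define $D$ and $D^\circ$ using $N = \Lambda^-$, which has signature $(2,10)$.

Marked Enriques surfaces on which $\kappa$ is K\"ahler are parametrized by the set $D_\kappa \subset D^\circ$, obtained from $D$ by removing $\delta^\perp$ for all $\delta \in \Lambda \cap \kappa^\perp$ of square $-2$. Let $\Gamma_\kappa$ be the group of isometries of $\Lambda$ which commute with $\iota^*$, fix $\kappa$, and preserve $P$. Let $\mathbb{H}$ be the upper half plane. The moduli stack is
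\[
\BB = [(D_\kappa \times \mathbb{H})/\Gamma_W], \qquad
\Gamma_W = \big(\Gamma_\kappa \times ((\Z/2)^2 \rtimes SL_2(\Z))\big)\big/(\iota^*,-1),
\]
where $(\Z/2)^2$ acts on $C$ by translations. We give the fibres the products of the Ricci-flat and flat K\"ahler forms.

\medskip
{\em Proof of Theorem \ref{th:main}.} Take an element of $\pi_1(\BB)$ with trivial monodromy. Its monodromy lifts in two ways to a product map of $X \times C$, and one of these lifts is isotopic to the identity. The action of that lift on cohomology shows that the image of our element in $\Gamma_W$ is a translation. A nonzero translation permutes the four conjugacy classes of involutions in $\pi_1(W)$ nontrivially. So the image in $\Gamma_W$ is trivial, and the element is represented by a loop $\gamma$ in $D_\kappa$, with $C$ constant.

Choose $\kappa' \in \Lambda^+_\R$ close to $\kappa$, such that $\Lambda \cap (\kappa')^\perp = \Lambda^-$. This class is still K\"ahler on all the surfaces along $\gamma$, and the monodromy in $Aut(W)$ remains trivial. Indeed, in a symplectic trivialization of the original family, the new forms are a loop of cohomologous forms close to a constant one. That loop can be contracted linearly through symplectic forms, and Moser's argument applies.

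Since $H^1(W;\R) = 0$, the isotopy from the monodromy to the identity is Hamiltonian. Lifting it, we find that $\phi_\gamma \times id$ is a Hamiltonian automorphism of $X \times C$, for the class $\kappa'$. By Corollary \ref{th:stable}, $\gamma$ is contractible in $D^\circ$. The family over $D^\circ = D_{\kappa'}$ then extends our loop of marked threefolds over a disc. This proves (2).

For (1), it is enough to see that $D_\kappa = D^\circ$. Suppose that $\delta \in \Lambda$ has square $-2$, and is orthogonal both to $\kappa$ and to a point of $D$. Then so is $\iota^*\delta$, and the two classes lie in a negative definite lattice. The square of $\delta+\iota^*\delta \in \Lambda^+$ is divisible by four, so $\delta \cdot \iota^*\delta$ is even. Also, $\iota^*\delta \neq \delta$. This leaves two possibilities: $\iota^*\delta = -\delta$, or $\delta \cdot \iota^*\delta = 0$. In the second case, $\delta+\iota^*\delta$ is the pullback of a class of square $-2$ orthogonal to $\kappa$, which is excluded by assumption. Hence $\delta \in \Lambda^-$, as required.

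This proves injectivity on $\pi_1$. The higher homotopy groups of $\BB$ are those of $D^\circ$, which vanish by Allcock's theorem. \qed

\end{document}
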